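# The nonlinear Dvoretzky theorem at the critical distortion

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bartal, Linial, Mendel and Naor showed that the largest subset of an $n$-point metric space that is guaranteed to embed in Hilbert space with distortion $D$ has logarithmic size for $D<2$ and polynomial size for $D>2$. We show that $D=2$ is a third regime, with size $\exp((\log n)^{1/2+o(1)})$. We also show that the size at distortion $2+\varepsilon$ is $n^{\Theta(\varepsilon)}$, and we prove the corresponding sharp results for Hausdorff dimension. This answers questions of Naor–Tao and Mendel–Naor.

## 1. Introduction

Call a metric space $(S,d)$ *$D$-ultrametric* if it carries an ultrametric $u$ with $u\le d\le Du$. Let $R_{\rm UM}(D,n)$ be the largest $m$ such that every $n$-point metric space has a $D$-ultrametric subset of size $m$. Define $R_2(D,n)$ in the same way for subsets that embed in Hilbert space with distortion at most $D$. Finite ultrametrics embed isometrically in Hilbert space, so $R_{\rm UM}\le R_2$. The letters $c,C$ denote positive absolute constants, and $B(x,r)$ is a closed ball.

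### Previous results

Bourgain, Figiel and Milman [4] proved that $R_2(D,n)\ge c(D)\log n$ for $D>1$. Bartal, Linial, Mendel and Naor [3] discovered a phase transition: both functions are of order $\log n$ for $1<D<2$, and grow polynomially for $D>2$. They proved
$$R_{\rm UM}(2+\varepsilon,n)\ge n^{c\varepsilon/\log(2/\varepsilon)}\quad(0<\varepsilon<1),\qquad R_2(D,n)\le Cn^{1-c/D}\quad(D>2).$$
Mendel and Naor [10] obtained the matching bound $R_{\rm UM}(D,n)\ge n^{1-C/D}$ for large $D$. Naor and Tao [14] gave the best previously known lower bounds for $D>2$. Near $2$ their exponent is again of order $\varepsilon/\log(1/\varepsilon)$, and they showed that it is optimal for their method. For Hausdorff dimension, Mendel and Naor [11] showed that distortion $2+\varepsilon$ retains a fraction $c\varepsilon/\log(2/\varepsilon)$ of the dimension, while distortion below $2$ may retain none.

Three questions about the transition remained open.

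1. What happens at $D=2$, for cardinality and for Hausdorff dimension? See [11, §1.2], [13] and [14, §1.2]. The results above give only $c\log n\le R_2(2,n)\le Cn^{1-c}$.
2. Does the exponent at distortion $2+\varepsilon$ tend to $0$ with $\varepsilon$? This was open even for ultrametrics [14, §1.2].
3. What is the correct dependence on $\varepsilon$ [11, §1.2]?

### New results

**Theorem 1.** For all $n\ge3$ and $0\le\varepsilon\le1$,
$$c\big(\sqrt{\log n}+\varepsilon\log n\big)\le\log R_{\rm UM}(2+\varepsilon,n)\le\log R_2(2+\varepsilon,n)\le C\big(\sqrt{\log n\,\log\log n}+\varepsilon\log n\big).$$

In particular, both functions equal $\exp((\log n)^{1/2+o(1)})$ at $D=2$. The bounds agree up to constants whenever $\varepsilon\ge\sqrt{\log\log n/\log n}$. For smaller $\varepsilon$ they differ by a factor $O(\sqrt{\log\log n})$, which we do not remove.

Let $\theta(D)=\liminf_n\log R(D,n)/\log n$, for either target. Theorem 1 and the known bounds for large $D$ give a single formula, up to absolute constants:
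$$\frac{\theta(D)}{1-\theta(D)}\asymp D-2\qquad\text{for all }D\ge2 .$$

The lower bound $n^{c\varepsilon}$ follows by applying the next theorem to the uniform measure, with $r$ small.

**Theorem 2.** Let $\mu$ be a Borel probability measure on a compact metric space $X$, and let $0<\varepsilon\le1$. There are a compact $(2+\varepsilon)$-ultrametric set $S\subseteq X$ and a Borel probability measure $\sigma$ on $S$ such that
$$\sigma(B(x,r))\le\mu\big(B(x,C\varepsilon^{-4}r)\big)^{c\varepsilon}\qquad(x\in X,\ r>0).$$

**Theorem 3.** Let $0<\alpha<\infty$.

(a) For $0<\varepsilon\le1$, every compact metric space of Hausdorff dimension $\alpha$ has a compact $(2+\varepsilon)$-ultrametric subset of Hausdorff dimension at least $c\varepsilon\alpha$.

(b) There is a compact metric space of Hausdorff dimension $\alpha$ in which, for every $\varepsilon\ge0$, every subset that embeds in Hilbert space with distortion $2+\varepsilon$ has Hausdorff dimension at most $C\varepsilon\alpha$. In particular, distortion $2$ forces dimension $0$.

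Sections 2 and 3 prove the lower bounds, Section 4 proves the upper bound, and Section 5 proves Theorem 3. Notation is local to each section. We use the following observation twice.

**Gluing.** Suppose that $D$-ultrametric sets $S_1,\dots,S_b$ are at mutual distance at least $t>0$, and that their union has diameter at most $Dt$. Then the union is $D$-ultrametric. Indeed, if $u_i$ is the ultrametric on $S_i$, use $\min(u_i,t)$ within $S_i$ and $t$ between different sets.

## 2. The lower bound at distortion exactly 2

**Proposition 2.1.** $R_{\rm UM}(2,n)\ge 2^{\frac12\sqrt{\log_2n}-2}$.

Any two points form an ultrametric, so this gives $R_{\rm UM}(2,n)\ge\exp(c\sqrt{\log n})$ for all $n$. The proof is a doubling recursion in the style of Erdős and Hajnal [5].

Fix an $n$-point metric space $X$. For $Y\subseteq X$, let $g(Y)$ be the largest size of a $2$-ultrametric subset of $Y$. Put $R=g(X)$.

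**Lemma 2.2.** If a nonempty set $Z\subseteq X$ has diameter at most $2t$, where $t>0$, then there is a nonempty $Z'\subseteq Z$ with $|B(z,t)\cap Z'|\ge|Z|/R$ for all $z\in Z'$.

*Proof.* While some remaining point $z$ has fewer than $|Z|/R$ remaining points in $B(z,t)$, delete that ball. The chosen centers have mutual distances in $(t,2t]$, so there are at most $R$ of them. Hence fewer than $|Z|$ points are deleted. ∎

**Lemma 2.3.** Let $q\ge1$ be an integer, and let $Y\subseteq X$ have $18R^4q$ points. There are $Y_1,Y_2\subseteq Y$, each of size at least $q$, with $g(Y)\ge g(Y_1)+g(Y_2)$.

*Proof.* All balls are taken in $Y$. Put $m=6R^3q$, so that $|Y|=3Rm$. Let $r(x)>0$ be the least radius with $|B(x,r(x))|\ge m$. Order $Y$ so that $r$ is nondecreasing, and join $x$ to an earlier point $y$ if $d(x,y)\notin[r(x),2r(x)]$.

An independent set in this graph is $2$-ultrametric, as witnessed by $u(x,y)=\max(r(x),r(y))$ for $x\ne y$. If every point had fewer than $2m$ earlier neighbors, greedy coloring would give an independent set of size at least $3R/2$. So some $x$ has at least $2m$ earlier neighbors. Put $t=r(x)$. Fewer than $m$ points are at distance less than $t$ from $x$, so
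$$L=\{y\in Y:\ r(y)\le t,\ d(x,y)>2t\}$$
has at least $m$ points. We have $\sum_{z}|B(z,t)\cap L|=\sum_{y\in L}|B(y,t)|\ge m^2$. Hence some $z$ satisfies $|B(z,t)\cap L|\ge m/(3R)=2R^2q$.

The sets $B(x,t)$ and $B(z,t)\cap L$ have diameter at most $2t$ and are at distance greater than $t$. By Lemma 2.2 they have nonempty subsets $Z_1,Z_2$ such that
$$|B(y,t)\cap Z_i|\ge2Rq\qquad(y\in Z_i,\ i=1,2).$$
Let $T$ be the least radius for which some point of one of these two sets has at least $q$ points of the other within distance $T$. Then $T>t$. By symmetry, assume that $a\in Z_2$ and that $Y_1=B(a,T)\cap Z_1$ has at least $q$ points.

Choose a largest $2$-ultrametric set $S_1\subseteq Y_1$. By minimality of $T$, each of its at most $R$ points has fewer than $q$ points of $Z_2$ at distance less than $T$. Therefore
$$Y_2=\{y\in B(a,T)\cap Z_2:\ d(y,S_1)\ge T\}$$
has at least $2Rq-Rq\ge q$ points. Both $S_1$ and $Y_2$ lie in $B(a,T)$, so $S_1$ can be glued to any $2$-ultrametric subset of $Y_2$. ∎

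*Proof of Proposition 2.1.* By induction, $|Y|\ge(18R^4)^j$ implies $g(Y)\ge2^j$. Put $s=\log_2R$ and take $j=\lfloor s\rfloor+1$. Then $n<(18R^4)^j$, so $\log_2n<(s+1)(4s+5)<4(s+2)^2$. ∎

## 3. The lower bound at distortion $2+\varepsilon$

The method of [14] passes from scale $1$ directly to scale about $\varepsilon$, which costs a logarithm. We instead allow branching at every dyadic scale. A variational principle chooses the balls so that the branches stay apart.

### 3.1 Choosing a ball

Fix $A\ge1$. A *hierarchy of depth $h$* on a finite metric space $Y$ is a sequence of nested partitions $\mathcal P_0=\{Y\},\mathcal P_1,\dots,\mathcal P_h$ such that:

- $\mathcal P_h$ consists of singletons;
- cells of $\mathcal P_l$ have diameter at most $A2^{-l}$;
- distinct cells of $\mathcal P_l$ are at distance at least $2^{-l}$.

Cells are regarded as vertices of a tree, and $l(V)$ is the level of the cell $V$.

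**Lemma 3.1.** Let $h\ge1$, let $\mu$ be a probability measure on $Y$, and let $\Lambda,\eta>0$. There is a probability measure $\nu\le e^{6A\Lambda}\mu$, supported in a ball of some radius $r$, with the following property. Every ball $B(y,r-\eta)$ is covered by a family $\mathcal V$ of cells of positive level with
$$\sum_{V\in\mathcal V}\nu(V)\exp\Big(\frac{\eta\Lambda}5\big(\tfrac54\big)^{l(V)}\Big)\le1.\tag{1}$$

*Proof.* For a probability measure $\nu$ on the support of $\mu$, let $r(\nu)$ be the least radius of a ball of $Y$ containing its support. Put
$$\Delta_l(\nu)=\log\max_{V\in\mathcal P_l,\ \mu(V)>0}\frac{\nu(V)}{\mu(V)},\qquad \Phi(\nu)=\Lambda r(\nu)+\sum_{l=1}^h\big(\tfrac23\big)^l\Delta_l(\nu).$$
Then $0=\Delta_0\le\Delta_1\le\dots\le\Delta_h$. The function $\Phi$ is lower semicontinuous, so it has a minimizer $\nu$. Let $r=r(\nu)$.

For $0\le l<h$, compare $\nu$ with $\nu'=\sum_{V\in\mathcal P_l}\nu(V)\mu(\cdot\mid V)$. We have $r(\nu')\le r+A2^{-l}$ and $\Delta_j(\nu')=\Delta_{\min(j,l)}(\nu)$. Minimality gives
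$$\big(\tfrac23\big)^{l+1}\big(\Delta_{l+1}(\nu)-\Delta_l(\nu)\big)\le A\Lambda2^{-l}.$$
Hence $\Delta_h(\nu)\le\frac32A\Lambda\sum_{l\ge0}(3/4)^l=6A\Lambda$, which is the density bound.

Suppose that $B(y,r-\eta)$ has no cover satisfying (1). Give the tree edge above $V$ the capacity that appears in (1). By max-flow min-cut, there is a probability measure $\nu''$ on $B(y,r-\eta)$ whose mass on each cell of positive level is at most that capacity. Then
$$\Phi(\nu'')\le\Phi(\nu)-\eta\Lambda+\frac{\eta\Lambda}5\sum_{l=1}^h\big(\tfrac56\big)^l<\Phi(\nu),$$
a contradiction. ∎

### 3.2 Random branching

Write $H(\mu)$ for Shannon entropy, with natural logarithms.

**Lemma 3.2.** Let $0<\eta<1/4$ and $\theta=\eta/(1200A)$. Suppose that every cell of level $j-1$ has at most $e^{N_j}$ children, where $N_{j+1}\le\frac54N_j$. For every probability measure $\mu$ on $Y$, there is a random $\frac2{1-4\eta}$-ultrametric set $S\subseteq Y$, possibly empty, such that
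$$\Pr[S\cap V\ne\emptyset]\le\mu(V)\,e^{\theta(N_1+\dots+N_{l(V)})}\quad\text{for every cell }V,\tag{2}$$
$$\mathbb E|S|\ge8^{-h}\exp\Big(\theta H(\mu)-\frac\theta{10}\sum_{j=1}^hN_j\Big).\tag{3}$$

*Proof.* We use induction on $h$. The claim is trivial if $|Y|=1$, so assume $h\ge1$ and $N:=N_1>0$. Take $\nu$ and $r$ from Lemma 3.1 with $\Lambda=N/(60A)$. Then $\nu\le e^{N/10}\mu$ and $\eta\Lambda/5=4\theta N$. We first build a random set $S_\nu$ adapted to $\nu$. Put
$$F(\nu)=8^{1-h}\exp\Big(\theta H(\nu)-\frac\theta{10}\sum_{j=2}^hN_j\Big).$$

Choose $Q\in\mathcal P_1$ with probability $\nu(Q)$. Apply the induction hypothesis to $Q$, with its metric doubled and with the measure $\nu(\cdot\mid Q)$. The resulting set $S'$ lies in the support of $\nu$ and satisfies
$$\Pr[S'\cap V\neq\emptyset]\le e^{-\theta N}\nu(V)e^{\theta(N_1+\dots+N_{l(V)})}\qquad(l(V)\ge1).\tag{4}$$
Since $N_1+\dots+N_l\le4N(5/4)^l$, inequalities (1) and (4) give
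$$\Pr[S'\cap B(y,r-\eta)\ne\emptyset]\le e^{-\theta N}\qquad(y\in Y).\tag{5}$$
The entropy of $Q$ is at most $N$. The chain rule and Jensen's inequality therefore give $\mathbb E|S'|\ge e^{-\theta N}F(\nu)$.

If $r<1/4$, then $\nu$ is supported in one cell of level $1$. In this case $\mathbb E|S'|\ge F(\nu)$, and we set $S_\nu=S'$.

If $r\ge1/4$, take $b=\lceil e^{\theta N}/2\rceil\le e^{\theta N}$ independent copies of $S'$. Simultaneously delete from each copy all points within distance $r-\eta$ of another copy. Let $S_\nu$ be the union of what remains. By (5), conditionally on one copy, each of its points survives with probability at least $1-(b-1)e^{-\theta N}\ge1/2$. Since $2r\le\frac2{1-4\eta}(r-\eta)$, gluing shows that $S_\nu$ has the required distortion.

In both cases $S_\nu$ satisfies (2) with $\nu$ in place of $\mu$, and $\mathbb E|S_\nu|\ge F(\nu)/4$.

We now decompose $\mu$ into such measures. Start with $\mu_1=\mu$. If $\mu_s$ has mass $q_s>0$, obtain $\nu_s$ as above from $\mu_s/q_s$. Let $p_s>0$ be maximal with $p_s\nu_s\le\mu_s$, and put $\mu_{s+1}=\mu_s-p_s\nu_s$. The support shrinks at each step, so the process ends with $\mu=\sum_sp_s\nu_s$. Since $\nu_s\le e^{N/10}\mu/q_s$ and $p_s=q_s-q_{s+1}$,
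$$H(\mu)-\sum_sp_sH(\nu_s)=\sum_sp_s\sum_y\nu_s(y)\log\frac{\nu_s(y)}{\mu(y)}\le\frac N{10}+\int_0^1\log\frac1q\,dq=\frac N{10}+1.$$
Take $S=S_{\nu_s}$ with probability $p_s$. Averaging gives (2). Jensen's inequality and $e^{-\theta}\ge1/2$ give (3). ∎

**Lemma 3.3.** There are $c_A,\varepsilon_A>0$, depending only on $A$, such that the following holds for $0<\varepsilon\le\varepsilon_A$. Let a finite metric space $Y$ carry an ultrametric $u$ with $u\le d\le Au$, whose nonzero values are within a factor $\varepsilon^{-3}$ of each other. For any positive weights $w$ on $Y$, there is a $(2+\varepsilon/2)$-ultrametric set $S\subseteq Y$ with
$$\sum_{y\in S}w(y)^{c_A\varepsilon}\ge\Big(\sum_{y\in Y}w(y)\Big)^{c_A\varepsilon}.$$

*Proof.* Let $n=|Y|\ge2$. We first find a $(2+\varepsilon/2)$-ultrametric subset of size at least $n^\zeta$, where $\zeta=c_A'\varepsilon\le1$. If $\log n\le\varepsilon^{-2}$, this follows from Proposition 2.1. Assume that $\log n>\varepsilon^{-2}$, and rescale so that $\max u=1$. The $u$-balls of radii $2^{-l}$ form a hierarchy of depth $h=O(\log(1/\varepsilon))=O(\log\log n)$.

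Regularize it from the bottom up. At each level, classify the surviving cells by the largest power of $2$ not exceeding their number of surviving children. Keep the class containing the most surviving points, and trim each of its cells to exactly that power of $2$. Each level loses a factor of at most $2(1+\log_2n)$. If $\varepsilon_A$ is small, there remain $n'\ge\sqrt n$ points. Every surviving cell of level $j-1$ now has the same number $D_j$ of children, and $\prod_jD_j=n'$.

Put $N_j=\sum_{l=j}^h(4/5)^{l-j}\log D_l$. These numbers satisfy the hypothesis of Lemma 3.2, and $\sum_jN_j\le5\log n'$. Apply that lemma to the uniform measure, with $\eta=\varepsilon/20$. We get a $(2+\varepsilon/2)$-ultrametric set of size at least $8^{-h}n^{\theta/4}$. This is at least $n^{\theta/8}$ for small $\varepsilon_A$, since $\theta\log n\ge1/(24000A\varepsilon)$.

We pass to weights as in [2]. The unweighted bound holds for every subset of $Y$. Normalize the weights $w_1\ge w_2\ge\cdots$ to have sum $1$. If $w_j\ge j^{-3}$ for some $j\ge2$, apply the unweighted bound to the $j$ heaviest points. This gives $\sum_Sw^{\zeta/3}\ge1$. Otherwise
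$$1-w_1\le w_2^{1/3}\sum_{j\ge2}j^{-2}\le w_2^{1/3},$$
and the two heaviest points give the same conclusion. ∎

### 3.3 Proof of Theorem 2

We use the ultrametric skeleton theorem of Mendel and Naor [12, Theorem 1.1] with exponent $1/2$; see [9] for a short proof. It gives an absolute constant $A$, a compact set $Y\subseteq X$, an ultrametric $u$ on $Y$ with $u\le d\le Au$, and a probability measure $\lambda$ on $Y$ with
$$\lambda(B(x,r))\le\mu(B(x,Ar))^{1/2}\qquad(x\in X,\ r>0).$$
What follows is a reduction to Lemma 3.3, modeled on metric composition [3].

It suffices to treat small $\varepsilon$. Rescale so that $u\le1$, and put $\tau=\varepsilon/(100A)$. A cell of level $j\ge0$ now means a $u$-ball of radius $\tau^j$ with positive $\lambda$-measure. The cells form a locally finite tree, and each infinite branch determines a point of $Y$.

**First pruning.** Work down from the root. Let $Q$ be a retained cell of even level, and let $\lambda_{ij}$ be the mass of the $j$th child of its $i$th child. Then
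$$\lambda(Q)\le\Big(\max_i\sum_j\sqrt{\lambda_{ij}}\Big)\Big(\sum_i\max_j\sqrt{\lambda_{ij}}\Big).$$
If the first factor is at least $\sqrt{\lambda(Q)}$, retain a maximizing child with all its children, and *mark* that child. Otherwise retain every child, and retain and mark one heaviest grandchild below each. Also mark the root.

Distribute mass among the retained grandchildren in proportion to $\sqrt\lambda$. This defines a probability measure $\nu$ on the retained branches, with $\nu(Q)\le\sqrt{\lambda(Q)}$ at even levels. Each retained branch has exactly one marked cell in levels $\{2i+1,2i+2\}$, for every $i\ge0$. Each marked cell other than the root is the only retained child of its parent.

**Second pruning.** Let $Q$ be a marked cell of level $j$. Call the next marked cells below it its *successors*. They have level at most $j+3$. Choose a point $x_V$ in each successor $V$. If $V'$ is another successor, then $V'$ is disjoint from the parent of $V$. Hence
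$$\tau^{j+2}\le\tau^{l(V)-1}<u(x_V,x_{V'})\le\tau^j,\qquad \operatorname{diam}V\le\frac{\varepsilon}{100}\,d(x_V,x_{V'}).\tag{6}$$
Since $\tau^{-2}\le\varepsilon^{-3}$, Lemma 3.3 applies to these points with weights $\nu(V)$. With $\zeta=c_A\varepsilon$, it selects successors satisfying $\sum_V\nu(V)^\zeta\ge\nu(Q)^\zeta$. Their representatives carry an ultrametric $u_Q$ with $u_Q\le d\le(2+\varepsilon/2)u_Q$.

Iterate this selection from the root, distributing mass in proportion to $\nu(V)^\zeta$. We obtain a compact set $S$ and a probability measure $\sigma$ on it, with $\sigma(V)\le\nu(V)^\zeta$ for every selected cell $V$.

**Distortion.** If $x,x'\in S$ lie in distinct successors $V,V'$ of $Q$, put $u'(x,x')=u_Q(x_V,x_{V'})$. The values assigned inside $V$ are at most $\operatorname{diam}V$, which is at most $u_Q(x_V,x_{V'})$ by (6). So $u'$ is an ultrametric. Again by (6), its distortion is at most
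$$\Big(2+\frac\varepsilon2\Big)\frac{1+\varepsilon/50}{1-\varepsilon/50}\le2+\varepsilon .$$

**Measure.** Let $B(x,r)$ meet $S$. If $2r\le\tau^2$, take the largest $i\ge0$ with $2r\le\tau^{2i+2}$. Then $B(x,r)\cap S$ lies in one cell of level $2i+2$. This cell lies in a selected cell, which lies in a cell $Q$ of level $2i$. If $2r>\tau^2$, take $Q=Y$. In both cases $Q\subseteq B(x,3A\tau^{-4}r)$, and
$$\sigma(B(x,r))\le\lambda(Q)^{\zeta/2}\le\mu\big(B(x,3A^2\tau^{-4}r)\big)^{\zeta/4}.$$
This proves Theorem 2. Together with Proposition 2.1, it gives the lower bound in Theorem 1. ∎

## 4. The upper bound

Let $n$ exceed a sufficiently large absolute constant, and let $1\le k\le\log n$ be an integer. Put
$$K=10^7k,\qquad\gamma=\frac1{9k},\qquad\delta=\frac\gamma{100},\qquad\kappa=\lceil(\log n)^8\rceil,$$
$$b=4K\kappa,\qquad h=b^{5K},\qquad m=\max\{\lceil n^{1/k}\rceil,\ h^6\}.$$

**Proposition 4.1.** There is an $n$-point metric space, with nonzero distances in $[2/3,2]$, in which every subset that embeds in Hilbert space with distortion $2+\frac1{3600k}$ has at most $m^5$ points.

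This gives the upper bound in Theorem 1. That bound is trivial if $n$ is bounded or $\varepsilon>1/3600$. Otherwise use $\log m\le C(k^{-1}\log n+k\log\log n)$, with
$$k=\Big\lfloor\min\Big\{\frac1{3600\varepsilon},\ \sqrt{\frac{\log n}{\log\log n}}\Big\}\Big\rfloor\qquad(1/0=\infty).$$

Our points will be the words of a random code. Some pairs will be at distance $\rho$ and some at distance $2\rho$, where $\rho$ depends on the number of common symbols. An embedding with distortion near $2$ must then reproduce $\rho$ on average. We use this to compress the embedded words, which is impossible for a large subset of a random code.

Let $\Sigma=[K]\times[m]$ be the set of *symbols*. A *partial word* is a subset of $\Sigma$ with at most one symbol in each of the $K$ positions. A *word* is a partial word of size $K$. An *extension* is a pair $(W,a)$ such that $a\in\Sigma\setminus W$ and $W+a:=W\cup\{a\}$ is a partial word.

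### 4.1 An incompressible code

We first specify the compression schemes to be excluded. Put $M=Kmb^{4K}$, so that $M\le hm\le m^{7/6}$. Let $\Psi$ be the set of affine functions $\psi$ on $\mathbb R^M$ with coefficients in $\frac1{100M}\mathbb Z$, with $\|\nabla\psi\|^2\le49k$, and with $|\psi(0)|\le82k$.

A *decoder* is an ordered list of at most $M$ extensions, each declared to be *terminal* or a *test*, subject to the following.

- For each $W$, at most $b$ extensions $(W,a)$ are terminal.
- Each test $(W,a)$ is equipped with a function $\psi_{W,a}\in\Psi$ and a family $\mathcal T_{W,a}$ of at most $2b^K$ partial words.

Each entry can be described with at most $m^3$ bits, so there are at most $2^{m^5}$ decoders.

Fix a decoder. A *link* is a pair $\{a,a'\}$ such that $a'\in W$ for some listed extension $(W,a)$. There are at most $KM\le hm$ links. A *label* is a sum of at most $44100k$ vectors of the form $\pm\nabla\psi_{W,a}/(490k)$. There are at most $(2M+1)^{44100k}\le m^{K/12}$ labels.

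Let $\ell$ be a label and $I$ a partial word, thought of as the part of a word already decoded. Call a test $(W,a)$ *active* if
$$W\subseteq I,\qquad a\notin I,\qquad I\text{ contains no member of }\mathcal T_{W,a},\qquad\psi_{W,a}(\ell)>\tfrac12 .$$
The *hints* for $(\ell,I)$ are the following symbols:

- every $a$ for which some $(W,a)$ with $W\subseteq I$ is terminal;
- for the first active test $(W,a)$, if there is one, the symbol $a$ and all symbols of members of $\mathcal T_{W,a}$.

There are at most $2^Kb+1+2Kb^K\le h$ hints.

The decoder *accepts* a word $x$ if there is a label $\ell$ such that, for every $I\subsetneq x$, the set $x\setminus I$ contains a hint for $(\ell,I)$ or both symbols of a link.

For a fixed label, an accepted word can be built from $\emptyset$ by steps that add one symbol (at most $h$ choices) or two symbols (at most $hm$ choices). The number $z=h+\sqrt{hm}$ satisfies $z^2\ge hz+hm$, so there are at most $z^K\le m^{2K/3}$ such sequences of steps. Thus each decoder accepts at most $m^{3K/4}$ words.

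Choose $n\le m^k$ words independently and uniformly. The probability that two of them share more than $3k$ symbols is at most $n^22^Km^{-3k}<1/2$. The probability that some decoder accepts at least $m^5$ of them is at most $2^{m^5}(nm^{-K/4})^{m^5}<1/2$. We can therefore fix a set $X$ of $n$ words such that
$$|x\cap y|\le3k\ \text{ for distinct }x,y\in X,\quad\text{and no decoder accepts }m^5\text{ words of }X.\tag{7}$$

The reason for the definition of labels is the following form of the perceptron argument [15].

**Lemma 4.2.** For every decoder and every $z\in\mathbb R^M$ with $\|z\|\le3$, there is a label $\ell$ with $|\psi_{W,a}(\ell)-\psi_{W,a}(z)|\le0.1$ for all tests.

*Proof.* Start with $\ell=0$. If a test function $\psi$ violates the bound, add $\pm\nabla\psi/(490k)$ to $\ell$, with the sign of $\psi(z)-\psi(\ell)$. This decreases $\|\ell-z\|^2$ by at least
$$\frac{0.2}{490k}-\frac{49k}{(490k)^2}=\frac1{4900k}.$$
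Initially $\|\ell-z\|^2\le9$, so there are at most $44100k$ steps. ∎

### 4.2 The metric

For each $x\in X$, choose an independent uniformly random set $P_x\subseteq\Sigma$. Call a pair of distinct words $x,y\in X$

- *short* if $y\setminus x\subseteq P_x$ and $x\setminus y\subseteq P_y$;
- *long* if $(y\setminus x)\cap P_x=\emptyset$ and $(x\setminus y)\cap P_y=\emptyset$.

Write $t_W=1-\gamma|W|$ and $\rho(x,y)=\sqrt{t_{x\cap y}}$. By (7), $2/3\le\rho(x,y)\le1$ for $x\ne y$. Define
$$d(x,y)=\begin{cases}\rho(x,y)&\text{if the pair is short},\\2\rho(x,y)&\text{if the pair is long},\\4/3&\text{otherwise}.\end{cases}$$

This is a metric for every choice of the sets $P_x$. All nonzero distances lie in $[2/3,2]$, and pairs that are not short have distance at least $4/3$. So $d(x,y)\le d(x,z)+d(z,y)$ needs checking only when $xy$ is long and both $xz$ and $zy$ are short. In that case $z\setminus x\subseteq P_x$ while $y\setminus x$ avoids $P_x$. Thus $z\cap y\subseteq x\cap y$, and $\rho(z,y)\ge\rho(x,y)$. Symmetrically $\rho(x,z)\ge\rho(x,y)$, as required.

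If $S\subseteq X$ embeds in Hilbert space with distortion $2+\frac1{3600k}=2+\frac\delta4$, we can scale and translate the embedding $f$ so that $\|f(x)\|\le3$ for all $x\in S$ and
$$\tfrac14d(x,y)^2\le q_f(x,y)\le(1+\tfrac\delta3)\,d(x,y)^2,\qquad\text{where }q_f(x,y)=\tfrac12\|f(x)-f(y)\|^2 .$$
Call such a map *admissible*. It satisfies $q_f\le4.5$, and
$$q_f(x,y)\le t_{x\cap y}+\delta/3\ \text{ on short pairs},\qquad q_f(x,y)\ge t_{x\cap y}\ \text{ on long pairs}.\tag{8}$$

### 4.3 Spread families

The following notion is adapted from work on sunflowers [1]. Let $W$ be a partial word with $|W|<K$. A family of words containing $W$ is *$W$-spread* if it has exactly $\kappa^{K-|W|}$ members, and each partial word $T\supseteq W$ lies in at most $\kappa^{K-|T|}$ of them.

**Lemma 4.3.** Let $\mathcal F$ be a family of words containing $W$, with no $W$-spread subfamily. Then $\mathcal F$ has a *$W$-cover*: a family of partial words strictly containing $W$, with at most $(K\kappa)^s$ members of size $|W|+s$ for each $s$, such that every word of $\mathcal F$ contains a member.

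*Proof.* Take a maximal $\mathcal U\subseteq\mathcal F$ in which each partial word $T\supseteq W$ lies in at most $\kappa^{K-|T|}$ words. Call $T$ saturated if equality holds. Every word of $\mathcal U$ is saturated, and every other word of $\mathcal F$ contains a saturated set by maximality. By hypothesis $W$ is not saturated. By double counting, there are at most $K^s|\mathcal U|/\kappa^{K-|W|-s}\le(K\kappa)^s$ saturated sets of size $|W|+s$. ∎

**Lemma 4.4.** The sets $P_x$ can be chosen so that, for every admissible $f$ on any $S\subseteq X$, every $W$, and all $W$-spread $\mathcal U,\mathcal V\subseteq S$,
$$\big|\mathbb E_{x\in\mathcal U,\,y\in\mathcal V}\ q_f(x,y)-t_W\big|\le\delta .$$

*Proof.* We use Janson's inequality [7, Theorem 2.14]. Consider events, each requiring a specified set of independent bits to equal $1$. Let $\mu$ be the sum of their probabilities. Let $\bar\Delta$ be the sum of the joint probabilities over ordered pairs of events that share a bit, including equal pairs. Then the probability that no event occurs is at most $\exp(-\mu^2/2\bar\Delta)$.

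Put $j=K-|W|$, $N=\kappa^j$ and $\beta=\delta/50$. Fix $W$-spread families $\mathcal U,\mathcal V\subseteq X$. Fix also a set $E\subseteq\mathcal U\times\mathcal V$ of at least $\beta N^2$ pairs with $x\cap y=W$, and regard them as unordered pairs. Such a pair is short exactly when $2j$ specified bits of the form $\mathbf 1[a\in P_x]$ equal $1$. So $\mu\ge4^{-j}\beta N^2/2$.

Two pairs share bits only if they have the form $xy,xy'$ with $s=|y\cap y'|-|W|\ge1$. They then share at most $2s$ bits, including when $y=y'$. By spreadness,
$$\bar\Delta\le16^{-j}(2N)^2\sum_{s\ge1}K^s\cdot2N\kappa^{-s}\cdot4^s\le16^{-j}\cdot\frac{64N^3K}\kappa .$$
Hence $E$ contains no short pair with probability at most
$$\exp\Big(-\frac{\beta^2\kappa N}{512K}\Big)\le\exp\big(-cN(\log n)^5\big).\tag{9}$$
Exchanging $0$ and $1$ gives the same bound for long pairs.

By the Johnson–Lindenstrauss lemma [8], any $n$ points in Hilbert space embed with distortion $1+\xi$ in dimension $O(\xi^{-2}\log n)$. Take $\xi=c\delta$ and round to a $c\delta$-net of the ball of radius $4$. This gives a fixed finite Euclidean set $\mathcal N$ with $\log|\mathcal N|\le C\delta^{-3}\log n=O((\log n)^4)$, such that every admissible $f$ has an approximation $g:S\to\mathcal N$ with $|q_g-q_f|\le\delta/6$.

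For $g:\mathcal U\cup\mathcal V\to\mathcal N$, let $E_\pm$ consist of the pairs in $\mathcal U\times\mathcal V$ with $x\cap y=W$ and $\pm(q_g(x,y)-t_W)>\delta/2$. For a given $N$ there are at most $(n|\mathcal N|)^{2N}\le\exp(CN(\log n)^4)$ triples $(\mathcal U,\mathcal V,g)$, and $W=\bigcap\mathcal U$ is determined. By (9) and a union bound over all $N$ and all triples, we can choose the $P_x$ so that every $E_+$ of size at least $\beta N^2$ contains a short pair, and every $E_-$ of that size contains a long pair.

Now let $g$ approximate an admissible $f$. By (8), $E_+$ has no short pair and $E_-$ has no long pair. So each has fewer than $\beta N^2$ pairs. At most $(K/\kappa)N^2\le\beta N^2$ pairs have $x\cap y\ne W$. All other pairs satisfy $|q_f-t_W|\le2\delta/3$. The average error is therefore at most $2\delta/3+3\beta\cdot4.5<\delta$. ∎

Fix such sets $P_x$, and an admissible map $f$ on $S\subseteq X$. It remains to find a decoder that accepts every word of $S$. Write $S_W=\{y\in S:W\subseteq y\}$.

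For a $W$-spread family $\mathcal U\subseteq S$, let $v_{\mathcal U}$ be the mean of $f$ on $\mathcal U$. Lemma 4.4 with $\mathcal V=\mathcal U$ shows that the variance of $f$ on $\mathcal U$ is within $\delta$ of $t_W$. Consequently, for every vector $z$ and every $W$-spread $\mathcal V\subseteq S$,
$$\mathbb E_{y\in\mathcal U}\|f(y)-z\|^2\ge\|v_{\mathcal U}-z\|^2+t_W-\delta,\tag{10}$$
$$\big|\mathbb E_{y\in\mathcal V}\|f(y)-v_{\mathcal U}\|^2-t_W\big|\le3\delta.\tag{11}$$
For (11), note that the expectation equals $2\,\mathbb E_{\mathcal U\times\mathcal V}\,q_f$ minus the variance on $\mathcal U$.

### 4.4 Reading symbols from the embedding

**Lemma 4.5.** For each partial word $W$ with $|W|<K$, there is a set $H_W$ of at most $b$ symbols with the following property. For every extension $(W,a)$ with $a\notin H_W$, there are

- a family $\mathcal T_{W,a}$ of partial words strictly containing $W$, with $W+a\notin\mathcal T_{W,a}$ and with at most $b^s$ members of size $|W|+s$ for each $s$;
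- an affine function $\phi_{W,a}$ with $\|\nabla\phi_{W,a}\|^2\le45k$ and $|\phi_{W,a}(0)|\le81k$,

such that every $y\in S_W$ containing no member of $\mathcal T_{W,a}$ satisfies
$$\phi_{W,a}(f(y))\ge0.9\ \text{ if }a\in y,\qquad\phi_{W,a}(f(y))\le0.1\ \text{ if }a\notin y.\tag{12}$$

*Proof.* If $S$ contains a $W$-spread family, let $v_W$ be the mean of $f$ on one such family. Call $y\in S_W$ *typical* if $\big|\|f(y)-v_W\|^2-t_W\big|\le3\delta$. If there is no such family, no word is typical.

By (11), the atypical words of $S_W$ split into two families with no $W$-spread subfamily. Let $\mathcal T_W$ be the union of their $W$-covers, and put $H_W=\{a:W+a\in\mathcal T_W\}$. Then $|H_W|\le2K\kappa\le b$.

Fix an extension $(W,a)$ with $a\notin H_W$, and write $W'=W+a$. If no word is typical, take $\mathcal T_{W,a}=\mathcal T_W$ and $\phi_{W,a}=0$. Otherwise a $W$-spread family exists, so $|W|\le3k$ by (7), and $|W'|<K$. There are two cases.

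*Case 1: the typical words of $S_{W'}$ include no $W'$-spread family.* Let $\mathcal T_{W,a}$ consist of $\mathcal T_W$ and a $W'$-cover of these words, and take $\phi_{W,a}=0$. Every word of $S_{W'}$ contains a member of $\mathcal T_{W,a}$, so (12) holds.

*Case 2: they include a $W'$-spread family, with mean $v$.* Typicality and (10) give $\|v-v_W\|^2\le(t_W+3\delta)-(t_{W'}-\delta)=\gamma+4\delta$. Define
$$\phi_{W,a}(z)=\gamma^{-1}\big(\|z-v_W\|^2-\|z-v\|^2\big).$$
This function is affine. Its gradient has squared norm at most $4(\gamma+4\delta)/\gamma^2\le45k$, and $|\phi_{W,a}(0)|\le9/\gamma=81k$.

A typical $y\in S_{W'}$ with $\phi_{W,a}(f(y))<0.9$ satisfies $\|f(y)-v\|^2>t_{W'}+7\delta$. By (11) and Lemma 4.3, these words have a $W'$-cover.

A typical $y\in S_W$ with $\phi_{W,a}(f(y))>0.1$ satisfies $\|f(y)-v\|^2<t_W-7\delta$. By (10) and Lemma 4.3, these words have a $W$-cover.

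Let $\mathcal T_{W,a}$ be the union of $\mathcal T_W$ and these two covers, with $W'$ removed. The set $W'$ can occur only in the last cover, and that cover is needed only for words not containing $a$. Thus (12) holds. There are at most $4(K\kappa)^s\le b^s$ members of size $|W|+s$. ∎

### 4.5 Proof of Proposition 4.1

**The decoder.** Start a list with all extensions $(\emptyset,a)$. Declare a listed extension $(W,a)$ terminal if $a\in H_W$, and a test otherwise. For each test $(W,a)$, add $(T\setminus\{a\},a)$ to the list for every $T\in\mathcal T_{W,a}$ such that $T\cup\{a\}$ is a partial word. Repeat until nothing new is added.

Each such step strictly enlarges $W$, because $T\ne W,W+a$. It enlarges $W$ by $s$ symbols in at most $b^s+b^{s+1}\le b^{3s}$ ways. Summing over sequences of increments, the list has at most
$$Km\sum_{s=0}^{K-1}2^sb^{3s}\le M$$
entries.

The gradients of the listed functions $\phi_{W,a}$ span a space of dimension at most $M$, which we identify with a subspace of $\mathbb R^M$. Let $z_x$ be the orthogonal projection of $f(x)$ onto it. Round the coefficients of $\phi_{W,a}$ to obtain $\psi_{W,a}\in\Psi$ with $|\psi_{W,a}(z_x)-\phi_{W,a}(f(x))|\le0.1$ for all $x\in S$. Together with the families $\mathcal T_{W,a}$, this defines a decoder.

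**It accepts every $x\in S$.** By Lemma 4.2 there is a label $\ell$ with
$$|\psi_{W,a}(\ell)-\phi_{W,a}(f(x))|\le0.2\quad\text{for all tests}.\tag{13}$$
Let $I\subsetneq x$, and choose $a\in x\setminus I$. Start from $(\emptyset,a)$. While the current extension $(W,a)$ is a test and $x$ contains some $T\in\mathcal T_{W,a}$, move to $(T\setminus\{a\},a)$. We end at a listed extension $(W,a)$ with $W+a\subseteq x$. It is either terminal, or a test for which $x$ contains no member of $\mathcal T_{W,a}$.

If $W\not\subseteq I$, then $x\setminus I$ contains a link. If $W\subseteq I$ and $(W,a)$ is terminal, then $a$ is a hint.

In the remaining case, (12) and (13) show that $(W,a)$ is active. Let $(W^*,a^*)$ be the first active test. Then $x\in S_{W^*}$, and $\phi_{W^*,a^*}(f(x))>0.3$ by (13). By (12), $x$ contains $a^*$ or a member of $\mathcal T_{W^*,a^*}$. Since the test is active, $I$ contains neither. So $x\setminus I$ contains a hint.

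Thus the decoder accepts all of $S$, and (7) gives $|S|<m^5$. This proves Proposition 4.1 and completes the proof of Theorem 1. ∎

## 5. Proof of Theorem 3

**(a)** By Frostman's lemma for compact metric spaces [6], there is a Borel probability measure $\mu$ and a finite constant $L$ with $\mu(B(x,r))\le Lr^{\alpha/2}$ for all $x$ and $r$. Theorem 2 gives a measure $\sigma$ on a compact $(2+\varepsilon)$-ultrametric set $S$ with $\sigma(B(x,r))\le L'r^{c\varepsilon\alpha/2}$. The mass distribution principle gives $\dim_HS\ge c\varepsilon\alpha/2$.

**(b)** We use an infinite composition of finite examples, as in [11]. Let $(k_j)$ take each positive integer value infinitely often. Let $(X_j,d_j)$ be the space of Proposition 4.1 with parameters $k_j$ and $n_j$. Write $p_j=n_1\cdots n_j$ and $p_0=1$. Choose each $n_j$ so large that
$$m^5\le n_j^{6/k_j},\qquad p_{j-1}\le n_j^{1/k_j},\qquad n_j^{1/\alpha}\ge3 .$$
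On $Z=\prod_jX_j$, put $d(x,y)=p_{j-1}^{-1/\alpha}d_j(x_j,y_j)$, where $j$ is the first index at which $x$ and $y$ differ. By the last condition, distances arising at later indices never exceed those arising at earlier ones. So $d$ is a metric, and $Z$ is compact.

There are $p_j$ cylinders of length $j$, each of diameter at most $2p_j^{-1/\alpha}$. Hence $\dim_HZ\le\alpha$. Suppose that a set has at least two points and that the smallest cylinder containing it has length $j$. Then its diameter is at least $\frac23p_j^{-1/\alpha}$, while the cylinder has uniform product measure $1/p_j$. The mass distribution principle gives $\dim_HZ=\alpha$.

Let $S\subseteq Z$ embed in Hilbert space with distortion $2+\frac1{3600k}$, and let $k_j=k$. Within a cylinder of length $j-1$, points with distinct $j$th coordinates form a scaled copy of a subset of $X_j$. So $S$ meets at most $p_{j-1}n_j^{6/k}\le p_j^{7/k}$ cylinders of length $j$. This holds for infinitely many $j$, so $\dim_HS\le7\alpha/k$.

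For $0<\varepsilon\le1/3600$, take $k=\lfloor1/(3600\varepsilon)\rfloor$. For $\varepsilon=0$, let $k\to\infty$. For $\varepsilon>1/3600$ the claim is trivial. ∎
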